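\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\av}[1]{\overline{#1}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The Willmore energy of genus two surfaces in the $n$--sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
The Willmore energy $\W(f)=\int_M(1+|H|^2)\,dA$ of a closed immersed surface
$f:M\to S^n$ is invariant under M\"obius transformations. In 1965 Willmore
\cite{W} conjectured that tori in $3$--space have energy at least $2\pi^2$,
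the area of the Clifford torus. In the 1980's Langer and Singer \cite{LS}
confirmed this for tori of revolution, by studying elastic curves in the
hyperbolic plane. Li and Yau \cite{LY} and Montiel and Ros \cite{MR} proved it
in every codimension for a range of conformal types. The solution by Marques and
Neves \cite{MN} gives more than was asked: $\W\ge2\pi^2$ holds for every
orientable surface of positive genus in $S^3$.

Their proof uses the min--max theory of hypersurfaces, and it is an open problem
whether their inequality holds in higher codimension. Ni and Wang \cite{NW}
recently proved it for tori. In higher genus it is known for Lagrangian
surfaces in $\mathbb C^2$ \cite{LeY} and for linearly full minimal surfaces of
large codimension \cite{WX}; non--orientable surfaces of odd genus are treated
in \cite{BK}. To our knowledge there is no genus greater than one for which the
inequality was known, even for minimal surfaces in $S^4$. We settle the case of
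genus two.

\begin{theorem*}
Let $M$ be a closed orientable surface of genus two and let $f:M\to S^n$,
$n\ge 3$, be a smooth immersion. Then $\W(f)\ge 2\pi^2$.
\end{theorem*}

Thus, in every codimension, the Clifford torus minimizes the Willmore energy
among orientable surfaces of genus one or two, and minimal surfaces of genus two
have area at least $2\pi^2$. We do not expect equality in genus two, although we
do not exclude it. The conjectured minimizer in $S^3$ is Lawson's surface
$\xi_{2,1}$ \cite{K}, whose energy is about $21.89$ \cite{HKS}. In genus three
and higher we obtain the inequality only under a condition on the conformal type
(Theorem \ref{t:criterion}).

The proof starts, like that of Ni and Wang, by averaging the immersion over a
family of closed curves and applying Wirtinger's inequality on each of them. On
a torus these curves are parallel geodesics. In genus two we use the levels of a
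harmonic map to the circle. Some of these levels are disconnected, and on them
Wirtinger's inequality fails.

Three ingredients overcome this. First, we let the M\"obius position of the
surface vary from level to level. This bounds $\W$ from below by a bending
energy of a closed loop in hyperbolic space, much as for a torus of revolution.
Second, the failure of Wirtinger's inequality allows this loop to slow down, but
a change of speed costs energy. We show that nothing is gained as long as the
disconnected levels fill somewhat less than a third of the circle. Third, in
genus two the harmonic map of least energy has exactly this property.

\section{Preliminaries and energy estimates}
Let $f:M\to S^n$ be a conformal immersion of a closed Riemann surface. A
\emph{height function} of period $T$ is a harmonic map $y:M\to\R/T\Z$ with
$\int_M|dy|^2=2\pi T$. Away from the zeros of $dy$ it has a local conjugate $x$,
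and $(x,y)$ are conformal coordinates. The flux of $y$ through each level is
$2\pi$, so that
\[
\av\varphi(t)=\frac1{2\pi}\int_{y=t}\varphi\,|dx|
\]
is the mean of $\varphi$ for a probability measure without atoms. The levels
have bounded length. By Green's formula, if $\varphi$ is Lipschitz then so is
$\av\varphi$, and $\av\varphi\,'=\av{\varphi_y}$. We denote by $I\subset\R/T\Z$
the set of regular values whose level is disconnected, and by $J$ its
complement.

Let $\Hy\subset\R^{n+1,1}$ be the hyperboloid model of hyperbolic
$(n+1)$--space, and let $Y=(f,1)$ be the lift of $f$ to the light cone. For
$a\in\Hy$ put
\[
\rho_a=-\ip Ya,\qquad Z_a=Y/\rho_a=a+f_a .
\]
Then $f_a$ maps into the unit sphere of $a^\perp$ and is M\"obius equivalent to
$f$. The mean of $Z_a$ is timelike, and we define $\Gamma_t(a)\in\Hy$ by
\[
\av{Z_a}(t)=r\,\Gamma_t(a),\qquad r^2=1-|\av{f_a}(t)|^2>0 .
\]
The fixed point of $\Gamma_t$ is the conformal barycenter of the level
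\cite{H}, \cite{DE}.

By a \emph{loop} we mean an $H^1$ map $\gamma:\R/T\Z\to\Hy$. We write
$c=|\gamma'|$ and $q=(1-c^2)_+$. For an $H^1$ vector field $N$ along $\gamma$
let
\begin{equation}\label{e:F}
\F(\gamma,N)=\int_0^T\Big(1_J\,q\,(1-|N|^2)-|N\wedge\gamma'|^2
-\ip{\nabla N}{\gamma'}\Big)\,dt .
\end{equation}
This is concave in $N$, and $\F(\gamma,0)\ge0$. A second loop $a$ determines the
field
\[
N_a=ra-\gamma,\qquad r=-1/\ip a\gamma,\qquad |N_a|^2=1-r^2,
\]
and every field with $|N|<1$ arises in this way. Since
$r'=r^2(\ip{a'}\gamma+\ip a{\gamma'})$, substitution gives
\begin{equation}\label{e:Fa}
\begin{split}
\F(\gamma,N_a)&=\int_0^T\Big(\max(1_J,c^2)\,r^2-r\ip{\gamma'}{a'}
-r^2\ip a{\gamma'}\ip\gamma{a'}\Big)\,dt\\
&=\int_0^T\Big(\max(1_J,c^2)\,r^2-\ip{(r\gamma)'}{a'}
+\ip{r\gamma}{a'}^2\Big)\,dt .
\end{split}
\end{equation}
The first integrand is convex in $\gamma'$. Hence, for fixed smooth $a$, the
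value $\F(\gamma,N_a)$ is weakly lower semicontinuous in $\gamma\in H^1$.

\begin{lemma}\label{l:energy}
Let $a$ be a Lipschitz loop and $\gamma(t)=\Gamma_t(a(t))$. Then
$\W(f)\ge2\pi\F(\gamma,N_a)$.
\end{lemma}

\begin{proof}
For fixed $a$ the immersion $f_a$ induces $\rho_a^{-2}$ times the metric of $f$.
The density $(1+|H|^2-K)\,dA$, with $K$ the Gau{\ss} curvature, is M\"obius
invariant. Therefore
\[
(1+|H|^2)\,dA=(1+|H_a|^2)\,dA_a-\Delta\log\rho_a\,dA .
\]
Let $X=\partial_yZ_a$, so that $dA_a=|X|^2dx\,dy$. In all these expressions we
now put $a=a(y)$ \emph{after} differentiating. Then $d\log\rho_a$ becomes a
Lipschitz $1$--form on $M$ with divergence
$\Delta\log\rho_a\,dA-\ip X{a'}\,dx\,dy$, and this integrates to zero. Thus
\begin{equation}\label{e:W}
\W(f)\ge2\pi\int_0^T\av{|X|^2-\ip X{a'}}\;dt .
\end{equation}

Put $Z=Z_{a(y)}=a+\phi$ and $s=\ip Z{a'}$. Then $\av Z=r\gamma$ and
$Z_y=X+sZ$. The integrand in \eqref{e:W} therefore equals
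$\av{|X|^2+s^2}-\ip{(r\gamma)'}{a'}$. By \eqref{e:Fa} it remains to show
\begin{equation}\label{e:two}
\av{|X|^2+s^2}\ge\max(1_J,c^2)\,r^2+\ip{r\gamma}{a'}^2 .
\end{equation}
A connected regular level is a circle parametrized by $x\in\R/2\pi\Z$. There
conformality and Wirtinger's inequality give
$\av{|X|^2}=\av{|\phi_x|^2}\ge\av{|\phi-\av\phi|^2}=r^2$. Moreover
$\av{s^2}\ge\av s^2=\ip{r\gamma}{a'}^2$.

On an arbitrary regular level, let $\nabla$ be the covariant derivative along
$a$. Then $Z_y=a'+\nabla\phi+sa$ and $\ip{Z_y}{Z_y}=|X|^2$, so that
$|X|^2+s^2=|a'+\nabla\phi|^2$. Differentiating $r^2=\av{|\phi-\av\phi|^2}$
shows $r'^2\le\av{|\nabla\phi-\nabla\av\phi|^2}$. Hence
\[
\av{|X|^2+s^2}\ge|a'+\nabla\av\phi|^2+r'^2=r^2c^2+\av s^2,
\]
where the equality expresses the Lorentz square of
$(r\gamma)'=a'+\nabla\av\phi+\av s\,a$ in two ways. This proves \eqref{e:two}.
\end{proof}

For constant $a$ the two estimates in \eqref{e:two} are those of
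\cite[Proposition 2.2]{NW}. In Lemma \ref{l:energy} the loop $\gamma$ depends on
$a$. We now show that we may nevertheless choose $N$ after $\gamma$. The last
step is the argument behind Fan's minimax inequality \cite{Fan}.

\begin{lemma}\label{l:select}
If $\sup_{|N|<1}\F(\gamma,N)\ge\pi$ for every loop $\gamma$, then
$\W(f)\ge2\pi^2$.
\end{lemma}

\begin{proof}
Fix $0<\delta<1$. The level measures, pushed forward by $f$, have no atoms and
depend continuously on $t$. Hence $|\av{f_a}(t)|\to1$ uniformly as
$a\to\infty$. There is thus a closed ball $B\subset\Hy$ which contains
$\Gamma_t(a)$ whenever $|\av{f_a}(t)|\le1-\delta$.

We claim that there are finitely many smooth loops $a_i$ such that every loop
$\gamma$ in $B$ satisfies $\F(\gamma,N_{a_i})>\pi-\delta$ for some $i$. If
$\int c^2$ is large, a constant loop will do by \eqref{e:Fa}. The remaining
loops form a weakly compact set. For each of them the hypothesis and
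approximation in $H^1$ provide a smooth $a$. Lower semicontinuity then gives a
finite subcover.

For weights $\theta_i\ge0$ with sum one, and for $t\in\R/T\Z$ and
$\gamma\in\Hy$, put
\[
b(\gamma)=\delta\gamma+(1-\delta)\sum\theta_i\,r_i\,a_i(t),\qquad
r_i=-1/\ip{a_i(t)}\gamma .
\]
Let $A(\gamma)\in\Hy$ be the normalization of this timelike vector. We show that
$\Gamma_t\circ A$ has a unique fixed point.

Let $v\perp a$ and $w\perp\gamma$ be unit vectors. Then
$|\ip vw|\le-\ip a\gamma$, and every future causal vector $Z$ satisfies
$|\ip Zv|\le-\ip Za$ and $|\ip Zw|\le-\ip Z\gamma$. For $\gamma=\Gamma_t(a)$ we
obtain
\[
r\,|\ip{d\Gamma_t(v)}w|=\big|\,\av{\ip{Z_a}v\ip{Z_a}w}\,\big|
<-\av{\ip{Z_a}\gamma}=r .
\]
The inequality is strict because $|\ip{Z_a}v|<1$ outside a finite set. For
$a=A(\gamma)$ the formula
$db(w)=\delta w+(1-\delta)\sum\theta_ir_i^2\ip{a_i}w\,a_i$ gives
$|\ip{db(w)}v|\le-\ip ba$. Thus $\|d\Gamma_t\|<1$ and $\|dA\|\le1$, and there is
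at most one fixed point. At a fixed point $\gamma$, with $a=A(\gamma)$,
\begin{equation}\label{e:N}
N_a=b(\gamma)-\gamma=(1-\delta)\sum\theta_iN_{a_i}.
\end{equation}
Hence $|\av{f_a}|=|N_a|\le1-\delta$ and $\gamma\in B$. Now deform the parameter
$\delta$ to $1$, where the conformal barycenter is a fixed point. All fixed
points stay in $B$, so the implicit function theorem yields existence. It also
shows that the fixed point $\gamma_\theta(t)$ is Lipschitz in $(\theta,t)$.

The sets $U_i=\{\theta:\F(\gamma_\theta,N_{a_i})>\pi-\delta\}$ form an open
cover of the simplex of weights. A subordinate partition of unity maps the
simplex to itself, and by Brouwer's theorem it fixes some $\theta$. Then
$\theta_i>0$ only if $\theta\in U_i$. Lemma \ref{l:energy}, \eqref{e:N} and
concavity give $\W(f)\ge2\pi(1-\delta)(\pi-\delta)$. Let $\delta\to0$.
\end{proof}

\begin{rem}
If $\gamma$ has unit speed and curvature less than $2$, the supremum of $\F$ is
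a quarter of the integral of the squared curvature. Lemma \ref{l:select} thus
extends the reduction used for tori of revolution in \cite{LS}.
\end{rem}

\section{Loops in hyperbolic space}
We verify the hypothesis of Lemma \ref{l:select} when $I$ is not too large. Put
\begin{equation}\label{e:tau}
\tau(T)=\begin{cases}1.28\,\dfrac T{2\pi}-0.48,&\sqrt2\,\pi\le T\le2\pi,\\[6pt]
\dfrac T3-1.3,&T>2\pi .\end{cases}
\end{equation}

\begin{theorem}\label{t:loops}
If $T\ge\sqrt2\,\pi$ and $|I|\le\tau(T)$, then
$\sup_{|N|<1}\F(\gamma,N)\ge\pi$ for every loop $\gamma$.
\end{theorem}

Fix $\gamma$. We first choose a time density $\vartheta$ with
$\min(c,1)\le\vartheta\le1$, and define $b$ by $2\pi b=\int_0^T\vartheta\,dt$.
\begin{itemize}
\item If $T\le2\pi$, let $\vartheta=1$, $k=b/2$ and $\sigma=4b/(4+b^2)$. Here
$1/\sqrt2\le b\le1$.
\item If $T>2\pi$, let $\vartheta=1-\kappa\,1_I(1-c)_+$, where $\kappa\in[0,1]$
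is maximal subject to $b\ge1$. Then $\kappa=1$ or $b=1$. Let $k=1/2$ and
$\sigma=2\pi/3-1.3/b$.
\end{itemize}
In both cases the weight $\omega=(2+\vartheta)/3\ge\vartheta$ satisfies
\begin{equation}\label{e:budget}
\int_I\omega\,dt\le\sigma b,\qquad\text{and hence}\qquad |J|\ge(2\pi-\sigma)b .
\end{equation}
In the first case this holds because $1.28b-0.48$ is the tangent at $b=1$ to the
convex function $4b^2/(4+b^2)$. In the second case insert
$T=2\pi b+\int_I(1-\vartheta)$ into $|I|\le T/3-1.3$. Finally, put
\[
\lambda=\Big(1-\frac8{7b}\Big)_+,\qquad\eps=\frac\lambda{15},\qquad
\beta=\frac{1-\lambda}2 .
\]

The test field will be built from the following functions of $R\ge0$:
\begin{gather*}
\nu=\tanh(R/b),\qquad\xi=\nu^2,\qquad u=1-\xi,\qquad
P=\tfrac12+\eps(\xi^2+\xi-1),\\
\chi=\nu\sqrt P,\qquad
w=\tfrac12+\eps-\chi^2=u\big(\tfrac12+\eps(1+\xi)^2\big),\\
E_1=u,\quad K_1=\Big(u\frac{d\chi}{d\nu}\Big)^2,\qquad
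E_2=b\nu\coth R-b\xi,\quad K_2=\Big(\frac{b\chi}{\sinh R}\Big)^2 .
\end{gather*}

\begin{lemma}\label{l:profile}
We have $E_1-K_1-w\ge\beta u\xi$ and $E_2-K_2-w\ge0$. If $b\ge1$, then also
$K_2+w\le u$.
\end{lemma}

\begin{proof}
From $(d\chi/d\nu)^2=(P+\xi\,dP/d\xi)^2/P\ge P$ one computes
\[
E_1-K_1-w=u\xi\Big(\tfrac12-\eps(6+3\xi-5\xi^2)
-\eps^2\,\frac{u\xi(1+2\xi)^2}P\Big).
\]
Here $6+3\xi-5\xi^2\le6.45$, $u\xi(1+2\xi)^2\le9/4$, $P\ge13/30$ and
$\eps\le1/15$. The bracket is therefore at least $\frac12-7\eps\ge\beta$.

For the other claims put $D=b\nu\coth R-1$ and $L=(b\nu/\sinh R)^2$. Then
$E_2=1+D-b\xi$, $K_2=PL$ and $L=(1+D)^2-b^2\xi$. It follows that
\begin{equation}\label{e:angular}
E_2-K_2-w=\tfrac12\big((b-1)^2\xi-D^2\big)
-\eps\big(u(1+\xi)^2+(\xi^2+\xi-1)L\big).
\end{equation}
Regard $D$ and $L$ as functions of $b$ for fixed $R/b$. The function $D$ is
increasing and convex, with values $0$ and $\xi$ at $b=1$ and $b=2$. The
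function $L$ is decreasing, with values $u$ and $u^2$ there.

If $b\le1$, then $\eps=0$ and $(b-1)\xi\le D\le0$, so \eqref{e:angular} is
nonnegative.

If $1\le b\le2$, then $0\le D\le(b-1)\xi$, and in particular $E_2\le u$. The
coefficient of $\eps$ in \eqref{e:angular} is affine in $L\in[u^2,u]$. Its
values at the ends are $u\xi(4+\xi-\xi^2)$ and $u\xi(3+2\xi)$, both at most
$5u\xi$. So \eqref{e:angular} is at least $u\xi\big((b-1)^2/2-5\eps\big)$. This
is nonnegative because $3b(b-1)^2\ge2(b-8/7)$ for $b\ge1$; the difference has
its minimum, about $0.02$, at $b=(2+\sqrt3)/3$. Consequently
$K_2+w\le E_2\le u$.

If $b\ge2$, then $D\ge(b-1)\xi$ and $L\le u^2$. Thus $E_2\ge E_1$ and
$K_2\le K_1$, and both claims follow from the first one.
\end{proof}

For $o\in\Hy$ write $\gamma=\cosh R\;o+\sinh R\;e$, with $e\perp o$ a unit
vector, and put $\Psi=\chi e$. We choose $o$ to minimize
$\int\hat\chi(R)\,\vartheta\,dt$, where $d\hat\chi/dR=\chi$. Then
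$\int\Psi\vartheta\,dt=0$. From now on the functions above are evaluated along
$\gamma$. Let $z=R'/c$, with $z=0$ where $c=0$, and put
\[
\zeta=\nu|z|,\qquad E=z^2E_1+(1-z^2)E_2,\qquad K=z^2K_1+(1-z^2)K_2 .
\]
Note that $u\le1-\zeta^2$. Lemma \ref{l:profile} gives
\begin{equation}\label{e:EK}
E-K-w\ge\beta u\zeta^2,\qquad\text{and}\qquad
K+w\le u-\beta u\zeta^2\ \text{ if }b\ge1 .
\end{equation}
We have $b^2|\Psi'|^2=c^2K$. Wirtinger's inequality in the variable
$\int\vartheta\,dt$, which has period $2\pi b$, therefore reads
\begin{equation}\label{e:wirt}
\int_0^T\Big(\frac{c^2K}\vartheta-\vartheta\chi^2\Big)dt\ge0 ,
\end{equation}
with $c^2/\vartheta=0$ where $\vartheta=0$.

The radial field $N_0=-\nu\operatorname{grad}R$ satisfies
\begin{equation}\label{e:N0}
-|N_0\wedge\gamma'|^2-\ip{\nabla N_0}{\gamma'}=c^2E/b .
\end{equation}
Adding a tangential field to it detects changes of speed. Put
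\[
\Phi=\tfrac12kuq,\qquad
G=\begin{cases}qu\big(b-bk^2uc^2-(2b-1)kc\zeta\big)&\text{on }J,\\
-qu\,kc\zeta&\text{on }I,\end{cases}
\]
and let $\Phi_+$ and $\Phi_-$ be the essential supremum and infimum of $\Phi$.

\begin{lemma}\label{l:speed}
$\displaystyle\sup_{|N|<1}\F(\gamma,N)\ge2(\Phi_+-\Phi_-)
+\frac1b\int_0^T(c^2E+G)\,dt$.
\end{lemma}

\begin{proof}
We work in a parallel frame along $\gamma$ over $\R$. Convolution with an even
mollifier $\eta_\delta$ preserves the periodicity of vector fields up to
holonomy. Let $v=\gamma'$, $v_\delta=v*\eta_\delta$,
$q_\delta=(1-|v_\delta|^2)_+$ and $\Phi_\delta=kuq_\delta/2$. Choose a
measurable sign $s=\pm1$ with $s\Phi_\delta'=|\Phi_\delta'|$. Put
$V=-sku\,v_\delta$ where $|v_\delta|<1$, and $V=0$ elsewhere. We test with
\[
N=N_0+V*\eta_\delta .
\]
Since $|N_0+V|\le\nu+u/2\le1$ and $N_0$ is uniformly continuous,
$|N|\le1+o(1)$ as $\delta\to0$. By concavity and $\F(\gamma,0)\ge0$, scaling $N$
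into the open unit ball does not affect the lower bound in the limit.

Since $u'=-2u\nu R'/b$, the correction contributes to the last term of
\eqref{e:F} the amount
\[
\int\ip V{v_\delta'}=\int\tfrac12sku\,q_\delta'
=\int|\Phi_\delta'|+\frac1b\int sk\,q_\delta u\nu R' .
\]
Here $q_\delta\to q$ in $L^2$, and so
$\int|\Phi_\delta'|\ge2(\Phi_+-\Phi_-)-o(1)$.

The remaining terms $Q(t,N)=1_Jq(1-|N|^2)-|N\wedge v|^2$ form a concave
quadratic polynomial in $N$ with $L^1$ coefficients. Jensen's inequality and the
continuity of translations in $L^1$ give
$\int Q(t,N)\ge\int Q(t,N_0+V)-o(1)$. Now $|V\wedge v|\le|v-v_\delta|$, and
$V+skuv\to0$ in measure on $\{c<1\}$. Therefore
\[
\int Q(t,N_0+V)=\int\Big(1_J\,qu\,(1-2sk\nu R'-k^2uc^2)
-|N_0\wedge v|^2\Big)+o(1).
\]
Add these contributions, and use \eqref{e:N0} and $\nu|R'|=c\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:loops}]
Put $\Rr=c^2(E-K/\vartheta)-\vartheta w+G$. By Lemma \ref{l:speed} and
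\eqref{e:wirt},
\[
\sup_{|N|<1}\F(\gamma,N)\ge\pi+2\pi\eps+2(\Phi_+-\Phi_-)
+\frac1b\int_0^T\Rr\,dt .
\]
In view of \eqref{e:budget} it suffices to prove the pointwise bounds
\begin{align}
(2\pi-\sigma)\,\Rr&\ge2\Phi&&\text{on }J,\label{e:J}\\
-\sigma\Rr&\le\omega\,(2\Phi+2\pi\eps)&&\text{on }I.\label{e:I}
\end{align}
Indeed, they give $\frac1b\int\Rr\ge2\Phi_--2\Phi_+-2\pi\eps$. Where $c\ge1$ we
have $\Phi=0$ and $\Rr=c^2(E-K-w)+(c^2-1)w\ge0$. So we may assume $c<1$.

\emph{The bound on $J$.} Put $\eta=c\zeta$, so that $uc^2\le1-q-\eta^2$. By
\eqref{e:EK} and $w\le u(\frac12+4\eps)$,
\begin{equation}\label{e:Jaux}
\frac\Rr{qu}\ge\frac{\beta\eta^2}q+b-\tfrac12-4\eps-bk^2(1-q-\eta^2)
-(2b-1)k\eta .
\end{equation}
Since $k\le\frac12$ and $\sigma\le2\pi/3$, we need the right hand side to be at
least $\frac1{2(2\pi-\sigma)}$. This number is below $0.12$ in general, and below
$0.092$ if $b\le1$, where $\sigma\le0.8$.

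If $b\le1$, then $\eps=0$, $\beta=\frac12$, $k=b/2$ and
$\eta^2/2q-(2b-1)k\eta\ge-qbk^2$. Thus \eqref{e:Jaux} is at least
$b-\frac12-b^3/4>0.11$.

If $b\ge1$, then $k=\frac12$, and the right hand side of \eqref{e:Jaux} equals
\[
\Big(\frac{\beta\eta^2}q+\frac{bq}4\Big)+\frac{b(1-\eta)^2}4
+\Big(\frac{(b-1)(1-\eta)}2-4\eps\Big).
\]
The first term is at least $0.7\eta$, because $b\beta\ge\frac12$. The second is
at least $\frac14-\frac\eta2$. The third is at least $-\frac4{15}\eta$, because
$4\eps\le\min\big(\frac4{15},\frac{b-1}2\big)$. The sum exceeds $0.18$, which
proves \eqref{e:J}.

\emph{The bound on $I$.} Write $g=q/2\le\frac12$, so that $\Phi=kug$. There are
three cases.

(i) Suppose $T\le2\pi$. Then $\vartheta=\omega=1$, and by \eqref{e:EK}
\[
-\Rr\le u\big(g+2kg\,c\zeta-\tfrac12c^2\zeta^2\big)\le ug\,(1+k^2)
=2\Phi/\sigma .
\]

(ii) Suppose $T>2\pi$ and $b=1$. Then $E=u$, $w=u/2$, $K=u(1-\zeta^2)/2$ and
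$\sigma<0.8$. Hence
\[
-\frac\Rr u=\frac12\Big(\vartheta+\frac{c^2}\vartheta\Big)-c^2+gc\zeta
-\frac{c^2\zeta^2}{2\vartheta}
\le\frac12\Big(\vartheta+\frac{c^2}\vartheta\Big)-c^2+\frac{\vartheta g^2}2 .
\]
The function $\frac12(\vartheta+c^2/\vartheta)-c^2-g\omega$ is convex in
$\vartheta\in[c,1]$ and nonpositive at both ends. Therefore
$-\Rr\le\frac54ug\omega\le2\Phi\omega/\sigma$.

(iii) Suppose $b>1$. Then $\vartheta=c$. With $d=1-c$, both parts of
\eqref{e:EK} give
\[
-\Rr=cd\,(K+w)-c^2(E-K-w)+ugc\zeta\le uc\,(d+g\zeta-\beta\zeta^2).
\]
Let $\sigma_0=2\pi/3-1.3\cdot7/8$, which is less than $23/24$. If $b\le8/7$, then
$\lambda=0$ and $\sigma\le\sigma_0$. Otherwise
$\sigma=(1-\lambda)\sigma_0+\lambda\,2\pi/3$ and
$\sigma\beta\ge(1-\lambda)\sigma_0/2$. In either case \eqref{e:I} follows from
the two inequalities
\begin{align}
\sigma_0\,\frac{3c}{2+c}\big(d+g\zeta-\tfrac12\zeta^2\big)&\le g,\label{e:E0}\\
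u\Big(\frac{2\pi c}{2+c}(d+g\zeta)-g\Big)&\le\frac{2\pi}{15}.\label{e:E1}
\end{align}
For \eqref{e:E0} use $g\zeta-\zeta^2/2\le g^2/2$ and
\[
\frac{3c}{2+c}\Big(\frac dg+\frac g2\Big)
=1+\frac d{3-d}\Big(\frac{3(1-d)(2-d)}4-\frac{1+d}{2-d}\Big)
\le1+\frac{d\,(1-\frac94d)}{3-d}\le\frac{24}{23}.
\]
For \eqref{e:E1}, concavity gives $c/(2+c)\le0.04+0.32c$, and so
\[
\frac{2\pi cd}{2+c}-g\le(1-c)(1.511c-0.248)<0.27 .
\]
Moreover $c(1-c^2)\le0.155\,(2+c)$, so that $2\pi cg/(2+c)<0.49$. The left hand
side of \eqref{e:E1} is therefore at most
\[
(1-\zeta^2)(0.27+0.49\zeta)\le(1.16-0.8\zeta)(0.27+0.49\zeta)<0.4<\frac{2\pi}{15}.
\qedhere
\]
\end{proof}

Together with Lemma \ref{l:select} this gives a criterion valid in every genus.

\begin{theorem}\label{t:criterion}
Suppose that $M$ has a height function of period $T\ge\sqrt2\,\pi$ with
$|I|\le\tau(T)$. Then $\W(f)\ge2\pi^2$ for every conformal immersion
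$f:M\to S^n$.
\end{theorem}

\begin{rem}
On a torus, take for the levels the shortest closed geodesics of the flat metric.
Then $I$ is empty and $T\ge\sqrt3\,\pi$, and we recover the inequality of
\cite{NW}.
\end{rem}

\section{Surfaces of genus two}
Let $M$ have genus two. The harmonic $1$--forms with integral periods form a
lattice of rank four and covolume one for the $L^2$ norm. Let $\alpha$ be a
shortest nonzero vector; its length is the invariant studied by Buser and Sarnak
\cite{BS}. Hermite's constant in dimension four is $\sqrt2$ \cite{KZ}, so
$\|\alpha\|^2\le\sqrt2$. Therefore
\[
y=T\int\alpha,\qquad T=2\pi/\|\alpha\|^2\ge\sqrt2\,\pi,
\]
is a height function. Harmonic forms minimize energy in their cohomology class.
Hence every closed $L^2$ form $\tilde\alpha$ which represents a nonzero integral
class satisfies
\begin{equation}\label{e:min}
\|\tilde\alpha\|^2\ge2\pi/T .
\end{equation}
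We use the flat metric $dx^2+dy^2$. Removing those components of levels which
contain a zero of $dy$ decomposes $M$ into flat cylinders.

\begin{lemma}\label{l:cylinders}
Either $I$ is empty, or $I$ is an interval of length $h$ and there are three
cylinders. One of them, $C_0$, lies over $J$ and has circumference $2\pi$. The
others, $C_1$ and $C_2$, lie over $I$ and have circumferences $2\pi p$ and
$2\pi(1-p)$ with $0<p\le\frac12$. At either end of $I$ they are joined along a
figure eight.
\end{lemma}

\begin{proof}
Let the cylinders have circumferences $\ell_i$ and heights $h_i$, so that
$\sum\ell_ih_i=2\pi T$. The form $dy/h_i$ on the $i$--th cylinder, extended by
zero, is integral. It is not exact, since it is not orthogonal to $dy$. Thus
$\ell_i/h_i\ge2\pi/T$ by \eqref{e:min}. If some $h_i\ge T$, this cylinder has the
whole area and height $T$, and $I$ is empty.

Otherwise every cylinder joins two different critical levels. Then the two zeros
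of $dy$ are simple and lie on different levels. Each lies on a figure eight, to
which three ends of cylinders are attached, so there are three cylinders. Each
cylinder covers one of the two arcs between the critical values, and each arc is
covered.
\end{proof}

\begin{lemma}\label{l:gap}
$|I|\le\tau(T)$.
\end{lemma}

\begin{proof}
Write $\tau=\tau(T)$, note that $\tau>0.42$, and suppose $h>\tau$. We construct
an integral class which contradicts \eqref{e:min}.

On the strip $[0,2\pi p]\times\R$ consider the bounded harmonic function which
equals $0$ on both sides for $y\le-\tau/2$, equals $1$ on both sides for
$y\ge\tau/2$, and has vanishing normal derivative on the sides in between. It is
symmetric about $x=\pi p$ and equals $\frac12$ on $y=0$. An exponential maps half
of the strip to a half plane, and the two Dirichlet rays to $[0,1]$ and
$[k^{-2},\infty)$, where $k=e^{-\tau/2p}$. The function therefore has energy
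$2K/K'=\pi/\mu$. Here $K$ and $K'$ are the complete elliptic integrals of modulus
$k$, and $\mu=\pi K'/2K$.

Since $k<1/\sqrt2$, the nome $\mathsf q=e^{-2\mu}$ is less than $e^{-\pi}$. With
$k'=\sqrt{1-k^2}$, Jacobi's formulas give
\[
\frac{1+\sqrt{k'}}{\sqrt k}=\frac{\theta_3+\theta_4}{\theta_2}
=\mathsf q^{-1/4}\,\frac{1+2\mathsf q^4+2\mathsf q^{16}+\cdots}
{1+\mathsf q^2+\mathsf q^6+\cdots}\le e^{\mu/2}.
\]
As $k\le e^{-\tau}$, we conclude that
\[
\mu\ge\frac\tau{2p}+\rho,\qquad
\rho=\rho(\tau)=2\log\big(1+(1-e^{-2\tau})^{1/4}\big).
\]

On $y\le-\tau/2$ expand the function in a sine series in $x$. Replace each
decaying exponential by the hyperbolic sine which agrees with it at $y=-\tau/2$
and vanishes at $y=-T/2$. Proceed symmetrically on $y\ge\tau/2$. This multiplies
the energy by at most $\coth\frac{T-\tau}{4p}\le\coth\frac{T-\tau}2$. We obtain a
function $\varphi_1$ on $[0,2\pi p]\times[-T/2,T/2]$, rising from $0$ at the
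bottom to $1$ at the top, whose energy is
\[
\mathcal E\le\frac{2\pi p}{\tau+2p\rho}\,\coth\frac{T-\tau}2 .
\]
Stretch it in the $x$--direction to a function $\varphi_2$ on a rectangle of
width $2\pi(1-p)$. Its energy is at most $\mathcal E(1-p)/p$.

Now cut $M$ along the middle circles of the three cylinders, and along the
vertical segments from the zeros of $dy$ to these circles. This gives four
rectangles of height $T/2$, two of width $2\pi p$ and two of width $2\pi(1-p)$.
We identify them with the lower and upper halves of the domains of $\varphi_1$
and $\varphi_2$, the line $y=0$ corresponding to the middle circles of $C_1$ and
$C_2$.

Let $\psi$ equal $(1-p)\,d\varphi_1$ on the first pair of rectangles and
$-p\,d\varphi_2$ on the second. This form is closed. Indeed, the $\varphi_i$ are
constant on the middle circles. They are constant on the vertical cuts in $C_0$,
because $h>\tau$. By symmetry they match across the cuts in $C_1$ and $C_2$.

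The form $\tilde\alpha=p\,dy/T+\psi$ has period $0$ on the horizontal circles,
period $1$ on a loop through $C_0$ and $C_1$, and period $0$ on a loop through
$C_0$ and $C_2$. These loops generate $H_1(M,\Z)$, so $\tilde\alpha$ represents a
nonzero integral class. The $L^2$ product of $\psi$ and $dy$ is
$2\pi p(1-p)-2\pi(1-p)p=0$, and $\|\psi\|^2\le(1-p)\mathcal E$. Thus
\eqref{e:min} gives $2\pi(1+p)/T\le\mathcal E$, whence
\begin{equation}\label{e:final}
\tau\le\frac{\tilde Tp}{1+p}-2p\rho,\qquad
\tilde T=T\coth\frac{T-\tau}2 .
\end{equation}

Suppose $T>2\pi$. Then $\tau>0.794$, $1.329<\rho<2\log2$ and
$T<\tilde T<T+0.06$. The right hand side of \eqref{e:final} increases for
$p\le\frac12$, since $4\tilde T/9>2\rho$. It is therefore at most
$\tilde T/3-\rho<T/3-1.3=\tau$, a contradiction.

Suppose $T=2\pi b$ with $1/\sqrt2\le b\le1$. Then $\tau\le0.8b$, so that
$\tilde T\le\hat T:=2\pi b\coth(2.74b)$. As functions of $b$, $\tau$ is affine,
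$\rho$ is concave and $\hat T$ is convex. For fixed $p$ it thus suffices to
contradict \eqref{e:final}, with $\hat T$ in place of $\tilde T$, at the two
endpoints. For every $p$ the right hand side is at most
$(\sqrt{\hat T}-\sqrt{2\rho})^2$. At $b=1/\sqrt2$ we have $\hat T<4.64$ and
$\rho>1.25$, so this is less than $0.33<\tau$. At $b=1$ we have $\hat T<6.34$ and
$\rho>1.33$, so it is less than $0.79<0.8=\tau$.
\end{proof}

\begin{theorem}
Every smooth immersion $f:M\to S^n$ of a closed orientable surface of genus two
satisfies $\W(f)\ge2\pi^2$.
\end{theorem}

\begin{proof}
Give $M$ the conformal structure induced by $f$. The height function of a
shortest integral harmonic form has period $T\ge\sqrt2\,\pi$, and
$|I|\le\tau(T)$ by Lemma \ref{l:gap}. Now apply Theorem \ref{t:criterion}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BK} J. Bernstein and D. Ketover, \emph{Willmore energy and minimal
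fillings}, arXiv:2610.26331.
\bibitem{BS} P. Buser and P. Sarnak, \emph{On the period matrix of a Riemann
surface of large genus}, Invent. Math. \textbf{117} (1994), 27--56.
\bibitem{DE} A. Douady and C. J. Earle, \emph{Conformally natural extension of
homeomorphisms of the circle}, Acta Math. \textbf{157} (1986), 23--48.
\bibitem{Fan} K. Fan, \emph{A minimax inequality and applications}, Inequalities
III, Academic Press, 1972, 103--113.
\bibitem{H} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de
membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris \textbf{270} (1970),
A1645--A1648.
\bibitem{HKS} L. Hsu, R. Kusner and J. Sullivan, \emph{Minimizing the squared
mean curvature integral for surfaces in space forms}, Experiment. Math.
\textbf{1} (1992), 191--207.
\bibitem{KZ} A. Korkine and G. Zolotareff, \emph{Sur les formes quadratiques
positives quaternaires}, Math. Ann. \textbf{5} (1872), 581--583.
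\bibitem{K} R. Kusner, \emph{Comparison surfaces for the Willmore problem},
Pacific J. Math. \textbf{138} (1989), 317--345.
\bibitem{LS} J. Langer and D. Singer, \emph{Curves in the hyperbolic plane and
mean curvature of tori in $3$--space}, Bull. London Math. Soc. \textbf{16}
(1984), 531--534.
\bibitem{LeY} J. Lee and E. Yeon, \emph{The Lagrangian Willmore conjecture in
$\mathbb C^2$}, arXiv:2611.39701.
\bibitem{LY} P. Li and S.-T. Yau, \emph{A new conformal invariant and its
applications to the Willmore conjecture and the first eigenvalue of compact
surfaces}, Invent. Math. \textbf{69} (1982), 269--291.
\bibitem{MN} F. C. Marques and A. Neves, \emph{Min-max theory and the Willmore
conjecture}, Ann. of Math. \textbf{179} (2014), 683--782.
\bibitem{MR} S. Montiel and A. Ros, \emph{Minimal immersions of surfaces by the
first eigenfunctions and conformal area}, Invent. Math. \textbf{83} (1986),
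153--166.
\bibitem{NW} R. Ni and P. Wang, \emph{The Willmore conjecture for $2$--tori in
the $n$--sphere}, arXiv:2612.14351.
\bibitem{WX} P. Wang and Z. Xie, \emph{Area gaps for minimal surfaces in
spheres}, arXiv:2610.28317.
\bibitem{W} T. J. Willmore, \emph{Note on embedded surfaces}, An. \c Sti. Univ.
``Al. I. Cuza'' Ia\c si Sec\c t. I a Mat. \textbf{11B} (1965), 493--496.
\end{thebibliography}

\end{document}
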